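\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{ques}{Question}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{A Calabi--Yau scheme over the integers}
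\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Everywhere good reduction; Calabi--Yau varieties; moduli of curves of genus one; Ramanujan's $\Delta$}

\begin{abstract}
We construct a smooth proper scheme over $\zz$, of relative dimension $11$, with trivial canonical bundle. By theorems of Abrashkin and Fontaine, there is no such scheme in relative dimension $1$, $2$ or $3$. The complex fibre of our example is simply connected, rigid, and without holomorphic forms of intermediate degree. Its middle cohomology is the two-dimensional Galois representation attached to Ramanujan's cusp form $\Delta$. The scheme is a moduli space of pointed curves of genus one. It is not projective.
\end{abstract}
\maketitle

\section{Introduction}
Minkowski's theorem, that $\qq$ has no nontrivial unramified extension, describes the smooth proper $\zz$-schemes of relative dimension zero. The problem of finding those of higher dimension goes back to Shafarevich in the case of curves, cf.\ Mazur \cite{Maz}. The familiar examples, such as flag varieties, toric varieties and $\overline{\cM}_{0,n}$, are rational. For varieties with trivial or torsion canonical bundle, the classical results are negative. Fontaine \cite{Fo1} and Abrashkin \cite{Ab1} proved that there is no nonzero abelian scheme over $\zz$. They later showed \cite{Ab2}, \cite{Fo2} that the generic fibre of a smooth proper $\zz$-scheme has $h^{i,j}=0$ whenever $i\ne j$ and $i+j\le 3$, which excludes K3 surfaces and Calabi--Yau threefolds. Schr\"oer \cite{Sch} excluded Enriques surfaces. See \cite{BMP} and \cite{Che} for recent work on surfaces and on hypersurfaces. These results leave the following question.

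\begin{ques}\label{ques:cy}
Is there a smooth proper scheme over $\zz$, of positive relative dimension, with trivial canonical bundle?
\end{ques}

The volume form of such a scheme would belong to a motive of conductor one which is not of Tate type. The first such motive that comes to mind is that of $\Delta=\sum\tau(m)q^m$, the cusp form of weight $12$ and level one. Mazur and van Straten asked whether every newform with rational coefficients comes from a Calabi--Yau variety, cf.\ \cite{ES}, \cite{PR}. For $\Delta$, their question takes the following form.

\begin{ques}\label{ques:delta}
Is there a smooth Calabi--Yau variety over $\qq$, of dimension $11$, whose middle cohomology is the Galois representation $\rho_\Delta$ attached to $\Delta$?
\end{ques}

Deligne \cite{De1} found $\rho_\Delta$ in the cohomology of the tenth fibre power of the universal elliptic curve. This space is birational to the moduli space $\cM_{1,11}$ of curves of genus one with eleven marked points, and it has Kodaira dimension zero \cite{BF}. Paranjape and Ramakrishnan \cite{PR} gave a Calabi--Yau model for it, allowing singularities. The usual compactifications do not answer either question: $\overline{\cM}_{1,11}$ is smooth over $\zz$ only as a stack, and its canonical bundle is not trivial.

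In this paper we answer Question \ref{ques:cy} affirmatively. Theorems \ref{thm:proper} and \ref{thm:cy} give a smooth proper scheme $X$ over $\zz$, with geometrically connected fibres of dimension $11$, such that
\[
\omega_{X/\zz}\cong\cO_X\qquad\text{and}\qquad H^{11}(X_{\overline\qq},\qq_\ell)\cong\rho_\Delta .
\]
The manifold $X(\cc)$ is simply connected and has $h^{i,0}=0$ for $0<i<11$, so it is Calabi--Yau in the strict sense. Conjecturally, $11$ is the least possible dimension, see Remark \ref{rem:optimal}. The same example answers Question \ref{ques:delta} among proper varieties. However, $X$ is not projective (Proposition \ref{prop:nonproj}), and we do not settle either question if projectivity is required.

The scheme $X$ parametrizes curves with trivial dualizing sheaf together with eleven marked points. The points may collide, as long as five of them stay distinct. Allowing collisions removes the boundary divisors which support the canonical class of $\overline{\cM}_{1,11}$. Keeping five points distinct kills all inertia groups of the moduli problem, including the wild and the infinitesimal ones at the primes $2$ and $3$. Over $\zz[1/6]$, this is one of Smyth's moduli spaces of $(m,\mathcal A)$-stable curves \cite{Smy}, with $m=4$ and all weights equal to $1/11$, and we find limits by his method of blowing up and contracting. To work over $\zz$ we use functions with two simple poles, as Lekili and Polishchuk \cite{LP} do for distinct marked points. Lemma \ref{lem:five} says that five points always give these functions a nonzero invariant. This one fact shows both that $X$ is a scheme and that it is separated. The canonical bundle is then trivial because the weights $4$ and $6$ of the Weierstrass coefficients add up to the number of marked points other than the origin.

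\section{Minimal curves and a lemma on five points}\label{sec:curves}

\subsection*{Basic examples}
Let $k$ be an algebraically closed field, of any characteristic. We call a connected reduced projective curve $C$ over $k$ \textit{minimal} if it is a local complete intersection and $\omega_C\cong\cO_C$. Examples are the smooth curves of genus one, and the cycles $N_l$ of $l\ge1$ projective lines.

For further examples, take $l\geq 1$ projective lines with coordinates $u_1,\dots,u_l$. Let $\Gamma_l$ be the curve obtained by gluing the points $u_j=0$ to a single point, with local ring
\begin{equation}\label{equ:ring}
\Bigl\{(f_1,\dots,f_l)\ \Big|\ f_1(0)=\dots=f_l(0),\ \ \textstyle\sum_j f_j'(0)=0\Bigr\}.
\end{equation}
For $l=1,2,3,4$, this singularity has the equations
\[
y^2=x^3,\qquad y(y-x^2)=0,\qquad xy(x-y)=0,\qquad xy=yz=zx,
\]
respectively, and the differential $(du_j/u_j^2)_j$ generates the dualizing sheaf everywhere. So these four curves are minimal. In general the singularity has multiplicity $l$ and embedding dimension at least $l-1$. If it is a complete intersection, then $l\ge 2^{l-2}$, and hence $l\le4$.

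The following is well known, cf.\ \cite{Smy}. We include a proof since we need all characteristics.

\begin{lemma}\label{lem:class}
A singular minimal curve is isomorphic to $N_l$ for some $l\ge1$, or to $\Gamma_l$ for some $l\le4$.
\end{lemma}
\begin{proof}
Let $\mathfrak c$ be the conductor divisor on the normalization $\tilde C$ of $C$. The sheaf $\omega_{\tilde C}(\mathfrak c)$ is trivial, and $\mathfrak c$ meets every component of $\tilde C$. Hence each component is a projective line on which $\mathfrak c$ has degree $2$. For a singular point $q$, let $l_q$ be its number of branches and $\delta_q\ge l_q-1$ its delta invariant. As $C$ is Gorenstein, the part of $\mathfrak c$ over $q$ has degree $2\delta_q$. Let $G$ be the bipartite graph whose vertices are the components and the singular points, and whose edges are the branches. Then
\[
1=p_a(C)=b_1(G)+\sum_q(\delta_q-l_q+1).
\]

Suppose $\delta_q=l_q-1$ for all $q$. Then the local ring at $q$ consists of all tuples of functions with a common value, so $\mathfrak c$ is reduced. Thus $l_q=2\delta_q$, which gives $l_q=2$. So $C$ is nodal, with two branches of nodes on each component, and is therefore a cycle.

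Otherwise $G$ is a tree and $\delta_q=l_q=:l$ for some $q$. The branches at $q$ lie on distinct components, and $\mathfrak c$ has multiplicity $2$ on each branch. These components contain no further singular point, so they make up $C$. In suitable coordinates, a generator $\omega$ of $\omega_C$ equals $(du_j/u_j^2)_j$. For $f\in\cO_{C,q}$ the residues of $f\omega$ over $q$ add up to zero, so $\cO_{C,q}$ lies in the ring \eqref{equ:ring}. Both rings have colength $l$ in the normalization, and hence they are equal.
\end{proof}

\subsection*{Functions with two poles}
A \textit{minimal family} is a flat proper morphism $\pi\colon C\to S$ of finite presentation whose geometric fibres are minimal curves. For such a family, $\lambda:=\pi_*\omega_{C/S}$ is a line bundle and $\pi^*\lambda\cong\omega_{C/S}$. All sections of $\pi$ considered below lie in its smooth locus.

Let $D$ be a nonempty sum of sections. On every fibre, $H^1(\cO(D))$ is dual to $H^0(\cO(-D))=0$. Hence $R^1\pi_*\cO(D)=0$, and $\pi_*\cO(D)$ is locally free of rank $\deg D$ and commutes with base change. In particular $\pi_*\cO(a)=\cO_S$ for a single section $a$.

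Assume that $S$ is affine and that $\omega$ generates $\lambda$. For disjoint sections $a,b$, it follows that there is a function
\[
h_{ab}\in H^0(C,\cO(a+b))\qquad\text{with}\qquad\res_a(h_{ab}\,\omega)=1,
\]
unique up to adding a function on $S$. On each fibre it has simple poles at both $a$ and $b$. For four pairwise disjoint sections put
\[
[ab|cd]_\omega:=h_{ab}(c)-h_{ab}(d)\in H^0(S,\cO_S).
\]
This does not depend on the choice of $h_{ab}$, and for a unit $u$ we have
\begin{equation}\label{equ:scale}
[ab|cd]_{\omega}=u\cdot[ab|cd]_{u\omega}.
\end{equation}

\begin{lemma}\label{lem:five}
Given five distinct smooth points of a minimal curve $C$ over $k$, there are four of them, $a,b,c,d$, with $[ab|cd]_\omega\ne0$.
\end{lemma}
\begin{proof}
Assume not. Then each $h_{ab}$ can be chosen to vanish at the other three points. Let $a,b,c,d,e$ be the five points in any order. The product $h_{ab}h_{cd}$ has no poles and vanishes at $e$, so it is zero. Now $h_{ab}$ is nonzero on the component containing $a$, and $h_{cd}$ is nonzero on the component containing $c$. Hence these components differ. So the five points lie on five different components, and $C$ is a cycle by Lemma \ref{lem:class}.

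Number the points $a_1,\dots,a_5$ in cyclic order and put $h=h_{a_1a_3}$. On the component of $a_1$, the function $h$ has degree one, so it takes different values at the two nodes there. It is constant on each of the two chains of components lying between those of $a_1$ and $a_3$. One chain contains $a_2$ and the other contains $a_4$. Thus $h(a_2)\ne h(a_4)$, a contradiction.
\end{proof}

\section{The moduli scheme}\label{sec:moduli}

\subsection{Setup}
Throughout this section let $n\ge5$.

\begin{defi}\label{def:X}
Let $X_n$ be the stack over $\zz$ of minimal families $C\to S$ with sections $p_1,\dots,p_n$ of the smooth locus, not necessarily disjoint, such that in every geometric fibre:
\begin{itemize}
\item[i)] each irreducible component contains one of the $p_i$;
\item[ii)] the set $\{p_1,\dots,p_n\}$ has at least five elements.
\end{itemize}
\end{defi}

\begin{thm}\label{thm:proper}
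The stack $X_n$ is a scheme, smooth and proper over $\zz$, with geometrically connected fibres of dimension $n$. It contains $\cM_{1,n}$ as a dense open subscheme.
\end{thm}

The proof occupies the rest of this section.

\subsection{Charts}

\begin{prop}\label{prop:scheme}
The stack $X_n$ is a smooth scheme of finite type over $\zz$, in which $\cM_{1,n}$ is open and dense.
\end{prop}
\begin{proof}
The stack of proper reduced curves which are local complete intersections is algebraic and smooth over $\zz$, and smooth curves are dense in it \cite{Sta}. Adding $n$ sections of the smooth locus gives a stack which is smooth over this one. The conditions of being connected of genus one, of $\pi^*\pi_*\omega\to\omega$ being an isomorphism, and conditions i) and ii), are all open. So $X_n$ is a smooth algebraic stack over $\zz$, and $\cM_{1,n}$ is open and dense in it.

By \cite[Theorem 1.1]{CFHR}, a line bundle on a reduced projective curve is very ample if it has degree at least $2p_a(B)+1$ on every subcurve $B$. On a minimal curve $p_a(B)\le1$. Hence $\cO(3D)$ is very ample for every sum $D$ of smooth points which meets all components. Taking $D=\sum p_i$, we see that all geometric points of $X_n$ occur in a single family over a Noetherian base, built from a Hilbert scheme. So $X_n$ is of finite type.

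It remains to show that every geometric point $\xi$ has an open neighbourhood which is a scheme. Renumber so that $p_1,\dots,p_l$, $l\geq 5$, are the distinct marked points of $\xi$. By Lemma \ref{lem:five}, some four of them satisfy $[ab|cd]_\omega\ne0$. Let $V\subset X_n$ be the open substack on which $p_1,\dots,p_l$ are disjoint, $D=p_1+\dots+p_l$ is relatively ample, and this bracket is invertible.

Consider a family $C\to S$ in $V$. By \eqref{equ:scale} there is a unique generator $\omega$ of $\lambda$ with $[ab|cd]_\omega=1$. Reading indices modulo $l$, let $g_j$ be the function $h_{p_jp_{j+1}}$, normalized to vanish along $p_{j+2}$. On each fibre, $g_{j-1}g_j$ and $g_{j-1}g_j^2$ have poles of exact orders $2$ and $3$ at $p_j$, and poles of smaller order elsewhere. Hence the $3l$ functions
\[
1,\qquad g_j\ \ (1\le j<l),\qquad g_{j-1}g_j,\ \ g_{j-1}g_j^2\ \ (1\le j\le l)
\]
are linearly independent on each fibre, and form a basis of $\pi_*\cO(3D)$. They define a closed embedding $C\hookrightarrow\pp^{3l-1}_S$, which commutes with base change and with every isomorphism of pointed families. Therefore the resulting morphism
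\[
V\longrightarrow\Hilb(\pp^{3l-1}_\zz)\times(\pp^{3l-1}_\zz)^n
\]
is fully faithful. So $V$ is an algebraic space with a monomorphism of finite type to a scheme. Such a morphism is separated and quasi-finite, and thus $V$ is a scheme by \cite[Th\'eor\`eme A.2]{LMB}.
\end{proof}

\subsection{Existence of limits}
Let $R$ be a complete discrete valuation ring with valuation $v$, uniformizer $\varpi$, fraction field $K$ and algebraically closed residue field $k$. Let $E$ be a smooth curve of genus one over $K$, with distinct points $p_1,\dots,p_n\in E(K)$.

By a \textit{model} we mean a minimal family $\cC$ over $R$, with generic fibre $E$, such that the sections $p_i$ lie in the smooth locus and satisfy condition i) of Definition \ref{def:X}. We call the model \textit{stable} if ii) holds as well. Every model is normal, since its generic fibre is smooth and its special fibre is reduced. Let
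\[
\mu(\cC):=\sum_{i<j}(p_i\cdot p_j)\ \geq 0
\]
be the sum of the intersection multiplicities of the sections.

\begin{lemma}\label{lem:zoom}
If a model $\cC$ is not stable, there is a model $\cC^+$ with $\mu(\cC^+)<\mu(\cC)$.
\end{lemma}
\begin{proof}
The marked sections meet the special fibre $C_0$ in $l\le4$ points. Choose marked sections $s_1,\dots,s_l$, one through each of these points, and put $D=\sum s_j$. Fix a generator $\omega$ of $\lambda$, and parameters $z_j$ along $s_j$ with $\omega\in(1+z_jR[[z_j]])\,dz_j$.

Let $\tilde\cC$ be the blow-up of $\cC$ at the $l$ points. We keep the notation $C_0,D,p_i$ for the strict transforms. The exceptional curve $F_j$ has coordinate $u_j=\varpi/z_j$. It meets $C_0$ at $u_j=0$, and $s_j$ at $u_j=\infty$. All marked sections pass through $\bigcup F_j\setminus C_0$, and every positive multiplicity $(p_i\cdot p_j)$ has dropped by one. At least one was positive, as $n>l$. It therefore suffices to contract $C_0$ in such a way that the special fibre becomes $\Gamma_l$.

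For $m\ge1$ put $A_m=H^0(\tilde\cC,\cO(mD))$. Expand $f\in H^0(\cC,\cO(mD))$ along $s_j$ as $\sum_{r\ge-m}c_{j,r}z_j^r$, with $c_{j,r}\in R$. The order of $f$ along $F_j$ is $\min_r(v(c_{j,r})+r)$. Hence
\[
A_m=\{f\in H^0(\cC,\cO(mD))\mid c_{j,-r}\in\varpi^rR\ \text{ for all } j\text{ and all } r\ge1\}.
\]
This is a free $R$-module of rank $ml$, and $f\in A_m$ restricts to $F_j$ as the polynomial
\[
f_j=\sum_{r=0}^m \varpi^{-r}c_{j,-r}\,u_j^r \bmod\varpi .
\]
The restriction of $f$ to $C_0$ has no poles, so it is a constant, and $f_j(0)$ equals this constant for all $j$. The residue theorem for $f\omega$ on $E$ gives $\sum_jc_{j,-1}\equiv0\bmod\varpi^2$, that is, $\sum_jf_j'(0)=0$. By \eqref{equ:ring}, restriction thus defines a map
\begin{equation}\label{equ:restrict}
A_m/\varpi A_m\longrightarrow H^0(\Gamma_l,\cO(mD_\infty)),
\end{equation}
where $D_\infty$ is the sum of the points $u_j=\infty$. If all $f_j$ vanish, then $f$ vanishes on $C_0$ too, and $f/\varpi\in A_m$. So \eqref{equ:restrict} is injective. Both sides have dimension $ml$, so it is bijective.

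In particular $\cO(2D)$ is globally generated on $\tilde\cC$: the function $1$ generates it away from $D$, and a lift of $(u_1^2,\dots,u_l^2)$ generates it along $D$. The Stein factorization of the associated morphism is
\[
\varphi\colon\tilde\cC\longrightarrow\cC^+:=\Proj\bigoplus_{m\ge0}A_m,\qquad A_0=R .
\]
The curves contracted by $\varphi$ are the components of the special fibre which are disjoint from $D$, namely those of $C_0$. So $\varphi$ is an open immersion on the complement of $C_0$. The scheme $\cC^+$ is flat and projective over $R$. Since the maps \eqref{equ:restrict} respect products, its special fibre is $\Gamma_l$, which is minimal because $l\le4$. Thus $\cC^+$ is the required model.
\end{proof}

\begin{prop}\label{prop:exist}
After a finite extension of $K$, there exists a stable model.
\end{prop}
\begin{proof}
We may assume that the elliptic curve $(E,p_1)$ has semistable reduction. The special fibre of its minimal regular model is then smooth or a cycle, and the $p_i$ pass through smooth points. Contracting the components which contain no $p_i$ leaves a special fibre which is again smooth or a cycle, cf.\ \cite[IV.1]{DR}. So a model exists. By Lemma \ref{lem:zoom}, a model with least $\mu$ is stable.
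\end{proof}

\subsection{Uniqueness of limits}

\begin{prop}\label{prop:unique}
If $\cC$ and $\cC'$ are stable models, the identity of $E$ extends to an isomorphism $\cC\cong\cC'$.
\end{prop}
\begin{proof}
Let $\omega$ and $\omega'$ be generators of $\lambda$ for the two models. Exchanging the models if necessary, we have $\omega'=u\omega$ on $E$, with $0\neq u\in R$.

\smallskip
\textit{First step: Weierstrass equations.} Fix an index $i$, and a parameter $z$ along $p_i$ in $\cC$ with $\omega\in(1+zR[[z]])\,dz$. There are functions
\[
x=z^{-2}+\cdots\in H^0(\cC,\cO(2p_i)),\qquad y=z^{-3}+\cdots\in H^0(\cC,\cO(3p_i)).
\]
Since $1,x,y,x^2,xy$ is an $R$-basis of $H^0(\cC,\cO(5p_i))$, they satisfy a Weierstrass equation with coefficients $a_1,a_2,a_3,a_4,a_6\in R$. Define $x',y'$ and $a_\nu'$ in the same way from $\cC'$. Comparing poles on $E$ gives
\[
x=u^2x'+r,\qquad y=u^3y'+su^2x'+t\qquad(r,s,t\in K).
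\]
The transformation formulas \cite[III.1]{Sil}, with the usual quantities $b_\nu,b'_\nu\in R$, include
\begin{align*}
u^6b_6'&=b_6+2rb_4+r^2b_2+4r^3,\\
u^8b_8'&=b_8+3rb_6+3r^2b_4+r^3b_2+3r^4,\\
u^2a_2'&=a_2-sa_1+3r-s^2,\\
u^6a_6'&=a_6+ra_4+r^2a_2+r^3-ta_3-t^2-rta_1.
\end{align*}
Subtracting the second from $r$ times the first gives a monic equation for $r$ over $R$. So $r\in R$, and then $s,t\in R$ by the last two formulas.

\smallskip
\textit{Second step: $u$ is a unit.} For $j\ne i$, the section $p_j$ is disjoint from $p_i$ in $\cC$ if and only if $x(p_j)\in R$, and likewise for $\cC'$. As $u,r\in R$, marked sections which are disjoint in $\cC'$ are therefore disjoint in $\cC$. Since $\cC'$ is stable, we find five marked sections which are pairwise disjoint in both models. For any four of them, \eqref{equ:scale} applied over $K$ gives
\[
[ab|cd]_\omega=u\cdot[ab|cd]_{\omega'}\in uR .
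\]
By Lemma \ref{lem:five}, applied to the special fibre of $\cC$, one of these elements is a unit. Hence so is $u$.

\smallskip
\textit{Third step: comparison of valuations.} We now have $R[x,y]=R[x',y']$. Let $Z$ be the component of the special fibre of $\cC$ which meets $p_i$, and let $v_i$ be the corresponding valuation of $K(E)$. It extends $v$, since the special fibre is reduced. The monomials $x^ey^f$ with $e\ge0$ and $f\in\{0,1\}$ form a $K$-basis of $K[x,y]$. Their restrictions to $Z$ have distinct pole orders at $p_i$, so they are linearly independent over $k$. It follows that
\[
v_i\Bigl(\sum c_{ef}\,x^ey^f\Bigr)=\min v(c_{ef}).
\]
Thus $v_i$ is determined by the ring $R[x,y]$, and is the same for both models.

By condition i), every component of either special fibre corresponds to some $v_i$. Put $D=\sum p_i$. By normality,
\[
H^0(\cC,\cO(mD))=\{f\in H^0(E,\cO(mD))\mid v_i(f)\ge0\text{ for all }i\}=H^0(\cC',\cO(mD))
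\]
for all $m\ge0$. As $D$ is ample on both models, the assertion follows by taking $\Proj$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proper}]
By Proposition \ref{prop:scheme}, $X_n$ is a smooth scheme of finite type over $\zz$. In the valuative criteria for separatedness and properness, it suffices to treat complete discrete valuation rings with algebraically closed residue field whose generic point maps into a given dense open subset, and finite extensions of $K$ are allowed, cf.\ \cite[4.18, 4.19]{DM}. So Propositions \ref{prop:exist} and \ref{prop:unique} show that $X_n$ is proper. Its generic fibre is geometrically irreducible of dimension $n$, since $\cM_{1,n}$ is dense. By Zariski's connectedness theorem, all geometric fibres are connected.
\end{proof}

\section{The case of eleven points}\label{sec:eleven}

From now on put $X=X_{11}$. We normalize the $\ell$-adic representation $\rho_\Delta$ so that a geometric Frobenius element at $p\ne\ell$ has trace $\tau(p)$.

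\begin{thm}\label{thm:cy}
The smooth proper $\zz$-scheme $X$ has the following properties.
\begin{itemize}
\item[a)] The canonical bundle $\omega_{X/\zz}$ is trivial.
\item[b)] The manifold $X(\cc)$ is simply connected.
\item[c)] For every prime $\ell$ one has $H^{11}(X_{\overline\qq},\qq_\ell)\cong\rho_\Delta$. The cohomology vanishes in all other odd degrees, and all composition factors of $H^{2i}(X_{\overline\qq},\qq_\ell)$ are isomorphic to $\qq_\ell(-i)$.
\item[d)] One has $H^j(X_\cc,\Omega^i)=0$ unless $i=j$ or $\{i,j\}=\{0,11\}$. In particular $h^{i,0}=0$ for $0<i<11$, and $X_\cc$ is rigid.
\end{itemize}
\end{thm}

\subsection{The boundary}\label{sec:strata}
We first list the geometric points of $X$ whose curve is singular, using Lemma \ref{lem:class}. If the curve has $l$ components, these divide $\{1,\dots,11\}$ into $l$ nonempty blocks. Fix this partition, and on each component call the marked point of least index its base point.

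\smallskip
\textit{Type $\Gamma_l$.} The substitutions $u_j\mapsto u_j/(1+c_ju_j)$ preserve the ring \eqref{equ:ring}, so we can move the base points to $u_j=\infty$. The automorphisms of $\Gamma_l$ which fix these points multiply all $u_j$ by one common scalar. The values of $1/u_j$ at the other marked points therefore identify the points of this type with the points of $\pp^{10-l}$ that satisfy condition ii).

\smallskip
\textit{Type $N_l$.} Choose one of the two orientations of the cycle. This gives a cyclic order of the blocks. It also identifies the smooth part of each component with $\Gm$, the base point being $1$. So oriented objects correspond to pairs consisting of a cyclic order and a point of $\Gm^{11-l}$ that satisfies ii). Changing the orientation reverses the cyclic order and inverts all coordinates. This involution has no fixed points, since points of $X$ have no nontrivial automorphisms.

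\smallskip
In particular, the reducible curves form a closed subset of codimension at least $2$ in $X_\qq$.

\subsection{The canonical bundle and the fundamental group}

\begin{proof}[Proof of Theorem \ref{thm:cy} a) and b)]
Let $W\subset X_\qq$ be the open set of irreducible curves, and let $\tilde W\to W$ be the $\Gm$-torsor of generators $\omega$ of $\lambda$. Over a $\qq$-scheme, a minimal family with irreducible fibres, equipped with $p_1$ and $\omega$, has a unique equation
\[
y^2=x^3+ax+b
\]
with $p_1$ at infinity and $\omega=dx/2y$, see \cite{De2}. Let $\cE\to\Aff^2$ be the relative smooth locus of this family of projective cubics over the $(a,b)$-plane, and let $\cE^{10}$ be its tenth fibre power. Then $\tilde W$ is the open subset of $\cE^{10}$ on which $p_1,\dots,p_{11}$ satisfy ii). The group $\Gm$ acts by
\[
(x,y,a,b)\mapsto(u^2x,\,u^3y,\,u^4a,\,u^6b).
\]

The relative differential $dx/2y$ generates $\Omega^1_{\cE/\Aff^2}$ and has weight $-1$. Hence
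\[
da\wedge db\wedge\frac{dx_2}{2y_2}\wedge\dots\wedge\frac{dx_{11}}{2y_{11}}
\]
is a nowhere vanishing form of top degree on $\tilde W$, of weight $4+6-10=0$. The canonical bundle of $\tilde W$ is equivariantly the pullback of that of $W$, so this invariant form descends to a trivialization of $\omega_W$. As $X_\qq\setminus W$ has codimension at least $2$, the canonical bundle of $X_\qq$ is trivial. Thus $\omega_{X/\zz}$ is represented by a divisor supported on the closed fibres $X_{\ff_p}$. By Theorem \ref{thm:proper} each of these fibres is a prime divisor, and it is the divisor of the function $p$. This proves a).

For b) we work over $\cc$. In the coordinates $(a,x,y)$, the complement of the zero section in $\cE$ is the complement in $\Aff^3$ of the curve $y=a+3x^2=0$. This is simply connected, and hence so is $\cE$. The morphism $\cE^{10}\to\Aff^2$ is smooth and surjective with connected fibres. By \cite[Lemma 1.5]{Nor}, $\pi_1(\cE^{10})$ is therefore generated by the image of $\pi_1(E^{10})$, for a general fibre $E^{10}$. Each of the ten factors $E$ lies in a copy of $\cE$ inside $\cE^{10}$, so $\pi_1(\cE^{10})=1$. The complement of $\tilde W$ in $\cE^{10}$ has codimension $7$, so $\pi_1(\tilde W)=1$. Finally, the maps $\pi_1(\tilde W)\to\pi_1(W)\to\pi_1(X(\cc))$ are surjective.
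\end{proof}

\subsection{Cohomology}
Let $p\ge5$ be a prime. For an elliptic curve $E/\ff_p$ with Frobenius eigenvalues $\alpha,\beta$, put $U_k(E)=\sum_{i=0}^k\alpha^i\beta^{k-i}$. We use the Eichler--Selberg trace formula in the following form \cite{Bir}, \cite{De1}, where $E$ runs over the $\ff_p$-isomorphism classes:
\begin{equation}\label{equ:trace}
\sum_E\frac{U_k(E)}{\#\Aut(E)}=
\begin{cases}
p&\text{if }k=0,\\
0&\text{if }k\text{ is odd},\\
-1-\Tr\bigl(T_p\mid S_{k+2}(\mathrm{SL}_2(\zz))\bigr)&\text{if }k\ge2\text{ is even}.
\end{cases}
\end{equation}

\begin{lemma}\label{lem:count}
There is $P\in\qq[T]$ with $\#X(\ff_p)=P(p)-\tau(p)$ for all primes $p\ge5$.
\end{lemma}
\begin{proof}
In a set of $N$ elements, the number of tuples with a given first entry and a given pattern of coincidences is a polynomial in $N$. Moreover, condition ii) depends only on this pattern.

We apply this to the description in Section \ref{sec:strata}, which is compatible with Frobenius. For type $\Gamma_l$, we count tuples in $\ff_p$ and divide by the free action of $\ff_p^\times$. The count is a polynomial divisible by $p-1$, since some block contains two distinct points. For type $N_l$, the number of rational points is half the number of oriented objects which Frobenius either fixes or reverses. The former are tuples in $\ff_p^\times$. The latter occur only for $l\le2$, and are tuples in the group of $(p+1)$-th roots of unity. So the singular curves contribute a polynomial in $p$.

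The smooth curves contribute $\sum_EF(\#E(\ff_p))/\#\Aut(E)$, where
\[
F(N)=N^{10}-\sum_{l=1}^4S(11,l)\prod_{j=1}^{l-1}(N-j),
\]
and $S(11,l)$ is the number of partitions of $\{1,\dots,11\}$ into $l$ blocks. Since $\#E(\ff_p)=p+1-(\alpha+\beta)$ and $\alpha\beta=p$, we can write
\[
F(\#E(\ff_p))=U_{10}(E)+\sum_{k<10}c_k(p)\,U_k(E)
\]
with polynomials $c_k$ independent of $E$ and $p$. There are no nonzero cusp forms of level one and weight less than $12$, and those of weight $12$ are the multiples of $\Delta$. The assertion now follows from \eqref{equ:trace}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cy} c) and d)]
Write $P=\sum e_iT^i$. By Lemma \ref{lem:count}, the Lefschetz trace formula and Chebotarev's theorem,
\[
\sum_j(-1)^j\,[H^j(X_{\overline\qq},\qq_\ell)]=\sum_ie_i\,[\qq_\ell(-i)]-[\rho_\Delta]
\]
in the Grothendieck group of $\ell$-adic Galois representations, tensored with $\qq$. As $X$ is smooth and proper, $H^j$ is pure of weight $j$ \cite{De3}. The representation $\rho_\Delta$ is pure of weight $11$, and it is irreducible \cite{Rib}. Comparing the parts of equal weight gives c).

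By the Hodge--Tate decomposition for smooth proper varieties \cite{Fal}, c) implies that $H^{2i}$ is of type $(i,i)$. The only cohomology in odd degree is $H^{11}$, of dimension $2$. By a) and Serre duality, it is accounted for by $H^0(\Omega^{11})$ and $H^{11}(\cO)$. This gives the vanishing in d). Finally, a) identifies the tangent bundle with $\Omega^{10}$, so $H^1(X_\cc,T)=0$.
\end{proof}

\begin{remark}\label{rem:optimal}
Let $Y$ be smooth and proper over $\zz$, of relative dimension $d>0$, with trivial canonical bundle. The Langlands conjectures attach to the constituent of $H^d$ containing the volume form a cuspidal algebraic automorphic representation of level one and motivic weight $d$. Chenevier and Lannes \cite[Theorem F]{CL} show that there is none for $0<d<11$. So under these conjectures $X$ has the least possible dimension. Unconditionally, the powers of $X$ answer Question \ref{ques:cy} in every dimension divisible by $11$.
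\end{remark}

\subsection{Failure of projectivity}
We conclude by showing that ``proper'' cannot be improved to ``projective'' for this particular scheme.

\begin{prop}\label{prop:nonproj}
The variety $X_\cc$ is not projective.
\end{prop}
\begin{proof}
Let $D_{ij}$ be the divisor $p_i=p_j$, and put $D=\sum_{i<j}D_{ij}$. The prime divisors in the complement of $\cM_{1,11}$ are the $D_{ij}$ and the closure of the locus of type $N_1$. The latter is the zero set of the discriminant, a section of $\lambda^{12}$. Moreover $\Pic(\cM_{1,11})\otimes\qq=0$ by \cite{AC}. So if $X_\cc$ were projective, averaging over $S_{11}$ would give an ample class $\alpha D+\beta\lambda$ with $\alpha,\beta\in\qq$. We evaluate this class on three complete curves in $X_\cc$.

First, fix a smooth curve with ten distinct points, and let the eleventh point move. Here $\lambda$ has degree $0$ and $D$ has degree $10$. So $\alpha>0$.

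Second, take type $\Gamma_4$ with blocks of sizes $3,3,3,2$. Every point of the corresponding $\pp^6$ satisfies ii). The homogeneous coordinates are integrals of $\omega$, and hence sections of $\lambda^{-1}$. So on a line, $\lambda$ has degree $-1$. The divisor $D_{ij}$ has degree $1$ for the ten pairs within a block, and degree $0$ for the other pairs. So $10\alpha>\beta$.

Third, take a general pencil of plane cubics. Its base points give disjoint sections of self-intersection $-1$, and $\lambda$ has degree $1$. Use four of these sections as $p_1,\dots,p_4$, and a fifth as $p_5=\dots=p_{11}$. Then $D$ has degree $-\binom72=-21$. So $\beta>21\alpha$.

The three inequalities are incompatible.
\end{proof}

\end{document}
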